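\documentclass{amsart}
\usepackage{amsmath,amssymb}
\def\R{\mathbf{R}}
\def\P{\mathbf{P}}
\def\E{\mathbf{E}}
\def\e{\mathbf{e}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{question}{Question}
\newtheorem{claim}{Claim}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\begin{document}
\title{Subgraph count variants on the Erd\H{o}s-McKay problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If $G$ is an $n$-vertex graph with no clique or independent set of size $C\log n$, which integers occur as the number of copies of a fixed graph $H$ in an induced subgraph of $G$? When $H$ is an edge this is the Erd\H{o}s-McKay problem, solved by Kwan, Sah, Sauermann and Sawhney. We show that for every connected $H$ on $h\geq 2$ vertices, every integer from $0$ to $\delta n^h$ occurs, where $\delta>0$ depends only on $C$ and $H$. The order of magnitude is best possible. For triangles this answers, in a strong form, a question of Tran, who asked for $\Omega(n^3)$ distinct values. We also show that the counts have bounded gaps throughout the bulk of their range.
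\end{abstract}
\maketitle

\section{Introduction: The Erd\H{o}s-McKay Problem for Edges}

An $n$-vertex graph is called $C$-\textbf{Ramsey} if all its cliques and independent sets have fewer than $C\log_2 n$ vertices. Such graphs are expected to share many features of random graphs. The first result in this direction is due to Erd\H{o}s and Szemer\'edi \cite{ES}.

\begin{theorem}\label{thm:ES}
For every $C$ there is an $\epsilon_0>0$ such that every sufficiently large $C$-Ramsey graph has edge density between $\epsilon_0$ and $1-\epsilon_0$.
\end{theorem}

Erd\H{o}s and McKay (see \cite{Erd}) asked about a much finer property.

\begin{question}
Is there a $\delta=\delta(C)>0$ such that every $C$-Ramsey graph on $n$ vertices has an induced subgraph with exactly $y$ edges, for each integer $0\le y\le\delta n^2$?
\end{question}

Alon, Krivelevich and Sudakov \cite{AKS} obtained all $y$ up to a small power of $n$. Narayanan, Sahasrabudhe and Tomon \cite{NST} showed that $n^{2-o(1)}$ different values occur, and Kwan and Sudakov \cite{KSu} improved this to $\Omega(n^2)$. Long and Ploscaru \cite{LP} proved a bipartite analogue. The question itself was settled by Kwan, Sah, Sauermann and Sawhney \cite{KSSS}.

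\begin{theorem}\label{thm:KSSS}
Fix $C,\eta>0$. If $G$ is a sufficiently large $C$-Ramsey graph with $m$ edges, then every integer $0\le y\le(1-\eta)m$ is the number of edges of an induced subgraph of $G$.
\end{theorem}

All of these results concern edges, whose number is a quadratic polynomial in the indicators of the chosen vertices. In the concluding remarks of \cite{KSu}, Kwan and Sudakov record a question of Tuan Tran about the first cubic case.

\begin{question}\label{q:tran}
Does every $C$-Ramsey graph on $n$ vertices have $\Omega(n^3)$ induced subgraphs with pairwise different numbers of triangles?
\end{question}

Adding a vertex changes the number of edges by a linear form in the other variables, but it changes the number of triangles by a quadratic form. One is therefore led to the polynomial Littlewood-Offord problem. For a general polynomial of bounded degree, the best possible bound on a point probability has order $n^{-1/2}$ (see Grebennikov \cite{Gre}), which is far too weak here. Costello \cite{Cos} showed that for bilinear forms one can do much better unless the form is close to having rank one. His method tests a large form on small tuples of its rows, as does one step of our proof.

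\section{Statement of Main Results}

Fix a connected graph $H$ on $h\ge2$ vertices. A \textbf{copy} of $H$ is a subgraph isomorphic to $H$, not necessarily induced. For a graph $G$ on the vertex set $V$ and for $U\subseteq V$, let $f(U)$ be the number of copies of $H$ in $G[U]$.

\begin{theorem}\label{thm:main}
For every $C$ there is a $\delta=\delta(C,H)>0$ with the following property. If $G$ is a $C$-Ramsey graph on $n$ vertices, then for every integer $0\le y\le\delta n^h$ there is a $U\subseteq V$ with $f(U)=y$.
\end{theorem}

\begin{corollary}
The answer to Question \ref{q:tran} is yes. More generally, for each $h\geq 2$, every integer up to $\delta(C,K_h)n^h$ is the number of $h$-cliques in an induced subgraph of $G$.
\end{corollary}

\begin{remark}
Since $f(V)=O(n^h)$, the range is optimal up to the value of $\delta$. Some hypothesis on $H$ is also needed. If $H$ is an edge together with an isolated vertex, then $f(U)$ is $|U|-2$ times the number of edges in $U$, and so is never a prime larger than $n^2$.
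\end{remark}

Theorem \ref{thm:main} will follow from an approximate statement which holds in a larger range.

\begin{theorem}\label{thm:gaps}
For every $C$ there is an integer $L=L(C,H)$ with the following property. Fix $\eta>0$, and let $G$ be a $C$-Ramsey graph on $n$ vertices, with $n$ sufficiently large. For every integer $y$ with
\[
\eta n^h\le y\le f(V)-\eta n^h,
\]
there is a $U\subseteq V$ with $y\le f(U)\le y+L$.
\end{theorem}

\begin{remark}
We know of no earlier result of either kind for $h\ge3$. We do not use Theorem \ref{thm:KSSS}, so the case $h=2$ gives a new and shorter solution of the Erd\H{o}s-McKay problem. It does not recover the full range of Theorem \ref{thm:KSSS}, nor the sharp probability estimates of \cite{KSSS}.
\end{remark}

The argument in \cite{Cos} makes two reductions. Decoupling, as in \cite{CTV}, replaces a polynomial by a multilinear form. Averaging then passes from that form to small tuples of rows, on which large concentration forces the rows to be nearly proportional. We make two similar reductions for characteristic functions in arbitrary degree (Lemma \ref{lem:tuples}). We then use the Ramsey property to produce tuples which are very far from proportional. This has to be done for the derivatives of $f$ of every order from $2$ to $h$, since each order controls its own range of frequencies. A discrete intermediate value argument and polynomial interpolation turn the resulting bounds into the existence of a subset with a prescribed count.

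Several other ingredients have precedents. The averaging in Lemma \ref{lem:tuples} is a form of the replication trick for Hal\'asz-type inequalities \cite{Hal,FJZ}. Decoupling was applied to Ramsey graphs in \cite{KSa,KSSS}, and for $h=2$ our Lemmas \ref{lem:low} and \ref{lem:high} are close to estimates in \cite{KSSS}. Decoupling at several orders and expanding the higher terms in a Taylor series are techniques from local limit theorems for $G(n,p)$ \cite{Ber,SS}. Exchanging vertices of similar degree is an idea from \cite{KSu}. Lemma \ref{lem:embed} adapts the richness arguments of \cite{PR,BS,KSu}.

Section \ref{sec:gaps} proves Theorem \ref{thm:gaps}, and Section \ref{sec:main} deduces Theorem \ref{thm:main}. We finish with some open problems.

\section{The Proof of Theorem \ref{thm:gaps}}\label{sec:gaps}

In this section $G$, $\eta$ and $y$ are as in Theorem \ref{thm:gaps}, and $n$ is large. Implied constants may depend on $C,H,\eta$ and on any parameter described as fixed. We write $\e(t)=\exp(2\pi it)$, $[k]=\{1,\dots,k\}$, and $\|t\|$ for the distance from $t$ to the nearest integer. Note that every set of at least $n^a$ vertices induces a $(C/a)$-Ramsey graph.

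For distinct vertices $x_1,\dots,x_j$, let $D_U(x_1,\dots,x_j)$ be the number of copies of $H$ which contain every $x_i$ and have all their other vertices in $U$. These numbers are the discrete derivatives of $f$ of order $j$. For $0\le j\le h$ they satisfy
\begin{equation}\label{eq:lip}
D_U=O(n^{h-j}),\qquad D_U-D_{U'}=O(|U\triangle U'|\,n^{h-j-1}).
\end{equation}

\begin{definition}
A set $P$ is $c$-\textbf{attached} to $U$ if it is disjoint from $U$ and each of its vertices has at least $cn$ neighbors in $U$.
\end{definition}

Theorem \ref{thm:gaps} follows from four lemmas. The first constructs a random subset whose count lands fairly near $y$ with polynomial probability. Here ``fairly near'' must mean much closer than $n^{h-1}$, the effect of adding one vertex.

\begin{lemma}\label{lem:window}
There are a constant $c_0=c_0(C,H,\eta)>0$ and sets $U_0,B,Y\subseteq V$ such that $B$ is $c_0$-attached to $U_0$ and
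\[
|B|=\lfloor n^{0.99}\rfloor,\qquad Y\cap B=\emptyset,\qquad |Y\triangle U_0|=O(n^{0.99}),
\]
with the following property. If $\xi$ is a uniformly random subset of $B$ and $X=f(Y\cup\xi)$, then
\[
\P(|X-y|\le n^{h-1.2})\ge n^{-3}.
\]
\end{lemma}

The next two lemmas bound the characteristic function of this $X$.

\begin{lemma}\label{lem:low}
For every fixed $A$, we have $|\E\,\e(\theta X)|\le n^{-A}$ whenever $n^{1.1-h}\le|\theta|\le n^{-0.1}$.
\end{lemma}

\begin{lemma}\label{lem:high}
For every fixed $A$ there is a positive integer $Q=Q(A,C,H)$ such that $|\E\,\e(\theta X)|\le n^{-A}$ whenever $\|Q\theta\|\ge n^{-0.2}$.
\end{lemma}

The last lemma says that such bounds make a distribution locally resemble a polynomial, which cannot vanish at many points.

\begin{lemma}\label{lem:interp}
Let $Z$ be an integer-valued random variable, and put $p(v)=\P(Z=v)$. Let $Q,d$ be positive integers and let $W\ge d+1$. Suppose that $|\E\,\e(\theta Z)|\le\epsilon$ whenever $\|Q\theta\|\ge\theta_0$. Then for all integers $v_0,y$ with $|v_0-y|\le W$,
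\[
p(v_0)\le(4\pi W\theta_0)^d+d(2W)^d\Big(\epsilon+\max_{y\le v<y+dQ}p(v)\Big).
\]
\end{lemma}

\subsection{The proof of Theorem \ref{thm:gaps}, assuming Lemmas \ref{lem:window} through \ref{lem:interp}}

We apply Lemma \ref{lem:interp} twice. Put $d=10(h+3)$. Let $X^*$ be a sum of $100hd$ variables, independent of each other and of $X$, each uniform on $\{1,\dots,\lceil n^{0.11}\rceil\}$. If $\|\theta\|\ge n^{-0.1}$, summing a geometric series gives $|\E\,\e(\theta X^*)|\le n^{-hd}$. Together with Lemma \ref{lem:low}, this shows that $Z=X+X^*$ satisfies the hypothesis of Lemma \ref{lem:interp} with
\[
Q=1,\qquad \theta_0=n^{1.1-h},\qquad \epsilon=n^{-hd}.
\]

Take $W=2n^{h-1.2}$. By Lemma \ref{lem:window}, some $v_0$ within $W$ of $y$ has $\P(Z=v_0)\ge n^{-h-2}$. Since $(4\pi W\theta_0)^d=O(n^{-h-3})$, Lemma \ref{lem:interp} gives
\[
\epsilon+\max_{y\le v<y+d}\P(Z=v)=\Omega(n^{-h-2-(h-1.2)d}).
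\]
The right side exceeds $2n^{-hd}$, so the maximum is at least $n^{-hd}$. As $X^*=O(n^{0.11})$, there is a $v_1$ with
\[
|v_1-y|\le n^{0.12},\qquad \P(X=v_1)\ge n^{-A_1},\qquad\text{where }A_1=hd+1.
\]

Now put $d'=13A_1$, and let $Q$ be given by Lemma \ref{lem:high} for $A=A_1+d'$. Apply Lemma \ref{lem:interp} to $X$ and $v_1$, with $d'$ in place of $d$ and with $W=n^{0.12}$, $\theta_0=n^{-0.2}$, $\epsilon=n^{-A}$. Both $(4\pi W\theta_0)^{d'}$ and $d'(2W)^{d'}\epsilon$ are $o(n^{-A_1})$. Hence $X$ takes some value in $[y,y+d'Q)$ with positive probability. The theorem follows with $L=d'Q$, which depends only on $C$ and $H$.

\subsection{The proof of Lemma \ref{lem:window}}

We first describe the small configurations on which the derivatives of $f$ will be tested. Fix $2\le j\le h$ and $r\ge1$. Let $\Sigma$ be the set of $\sigma\in\{\pm1\}^j$ with $\sigma_1\cdots\sigma_j=1$. Put $\Gamma=[r]^{j-1}\times\Sigma$ and $k=|\Gamma|$, and write elements of $[r]^{j-1}$ as $p=(p_2,\dots,p_j)$.

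\begin{definition}
A \textbf{frame} is a family of $jk$ distinct vertices $x_{s,\gamma}$, for $s\in[j]$ and $\gamma\in\Gamma$, two of which are adjacent exactly when they have the same $\gamma$. Identifying vertices with basis vectors of $\R^V$, put
\[
v_{1,p}=\sum_{\sigma\in\Sigma}\sigma_1x_{1,(p,\sigma)},\qquad
v_{s,q}=\sum_{p:\,p_s=q}\ \sum_{\sigma\in\Sigma}\sigma_sx_{s,(p,\sigma)}\quad(2\le s\le j,\ q\in[r]).
\]
Let $T$ be a function on $j$-tuples of distinct vertices, extended multilinearly. Its \textbf{test matrix} on the frame is the square matrix
\[
\big(T(v_{1,p},v_{2,q_2},\dots,v_{j,q_j})\big)_{p,q\in[r]^{j-1}}.
\]
\end{definition}

\begin{lemma}\label{lem:frames}
Fix $j,r$ and $c_0>0$. There is a constant $b>0$ such that the following holds for large $n$. If $P$ is $c_0$-attached to $U$ and $|P|\ge n^{1/2}$, then on at least $b|P|^{jk}$ frames in $P$, the test matrix of $D_U$ has least singular value at least $bn^{h-j}$.
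\end{lemma}

We postpone the proof. Only the case $j=2$, $r=1$ is needed for now. A frame is then an induced matching $\{xz,x'z'\}$, and the test matrix is the single number
\begin{equation}\label{eq:double}
D_U(x,z)-D_U(x',z)-D_U(x,z')+D_U(x',z').
\end{equation}

We will approach $y$ by large steps, which delete a vertex, and then by small steps, which exchange two similar vertices.

\textbf{Large steps.} By Theorem \ref{thm:ES} and averaging, there are disjoint sets $J_1,J_2$ of size $\lfloor\eta n/4h\rfloor$ with $\Omega(n^2)$ edges between them. For a suitable constant $c_0$, some $P\subseteq J_2$ of size $\Omega(n)$ is $c_0$-attached to $J_1$. At most $\eta n^h/2$ copies of $H$ meet $J_1\cup J_2$, so $f(J_1)<y$ and $f(V\setminus J_2)\ge y+\eta n^h/2$. Adding vertices one at a time, we find $J_1\subseteq U_0\subseteq V\setminus J_2$ with
\[
0\le f(U_0)-y-n^{h-0.4}=O(n^{h-1}).
\]

For $\tau\le n^{0.996}$, form $U_{\tau+1}$ from $U_\tau$ by deleting a vertex which lies in the most copies of $H$ in $G[U_\tau]$. Throughout this range $f(U_\tau)\ge y/2$. Hence, for every $S$ disjoint from $U_0$,
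\begin{equation}\label{eq:step}
f(U_\tau\cup S)-f(U_{\tau+1}\cup S)=\Theta(n^{h-1}).
\end{equation}
Choose any $B\subseteq P$ of size $\lfloor n^{0.99}\rfloor$. Let $\tau_0$ be the last index for which $\E f(U_{\tau_0}\cup\xi)\ge y+n^{h-0.4}$. By \eqref{eq:lip} and \eqref{eq:step}, $\tau_0=O(n^{0.99})$, and this expectation is at most $y+2n^{h-0.4}$. From now on $\tau$ ranges from $\tau_0$ to $\tau_1=\tau_0+\lceil n^{0.72}\rceil$.

\textbf{Small steps.} By the pigeonhole principle there is a set $P_1\subseteq P\setminus B$ of size $\lfloor n^{0.7}\rfloor$ on which the numbers $\E D_{U_{\tau_0}\cup\xi}(x)$ vary by $O(n^{h-1.3})$. Put $N=\lfloor|P_1|/4\rfloor$, and apply Lemma \ref{lem:frames} to $P_1$ and $U_0$. Averaging over a random choice, we find disjoint pairs $(x_i,x_i')$ and $(z_l,z_l')$ in $P_1$, for $i,l\in[N]$, such that \eqref{eq:double} with $U=U_0$ has absolute value $\Omega(n^{h-2})$ for $\Omega(N^2)$ choices of $(i,l)$.

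A vector $\omega=(s,s')\in\{\pm1\}^N\times\{\pm1\}^N$ selects a set $S(\omega)$ with one vertex from each pair, the sign $+1$ selecting the unprimed vertex. Put
\[
f_\tau(\omega)=f(U_\tau\cup\xi\cup S(\omega)).
\]
This is a multilinear polynomial of degree at most $h$ in $\omega$. A coefficient of degree $d$ is an average of signed derivatives of $f$ of order $d$. By \eqref{eq:lip} it is $O(n^{h-d})$, and it changes by $O(n^{h-d-1})$ when one vertex is added to or removed from $\xi$. The coefficient of $s_is_l'$ is a quarter of \eqref{eq:double} at $U=U_0$, up to an error $o(n^{h-2})$.

Fix $\tau$, and let $M_{il}$ be the expectation over $\xi$ of that coefficient. Then $\Omega(N)$ rows of $M$ have Euclidean norm $\Omega(N^{1/2}n^{h-2})$. By Khintchine's inequality, a random $s'$ satisfies $\E\sum_i|(Ms')_i|=\Omega(N^{3/2}n^{h-2})$. We may therefore fix $s,s'$, depending on $\tau$ but not on $\xi$, with $s^TMs'=\Omega(n^{h-0.95})$. Put
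\[
\Delta_\tau=f_\tau(s,s')-f_\tau(-s,s')-f_\tau(s,-s')+f_\tau(-s,-s').
\]
Only monomials of odd degree in both $s$ and $s'$ contribute to $\Delta_\tau$. Consequently
\[
\E\Delta_\tau=4s^TMs'+O(N^4n^{h-4})=\Omega(n^{h-0.95}),
\]
and changing one vertex of $\xi$ changes $\Delta_\tau$ by $O(N^2n^{h-3})=O(n^{h-1.6})$. Let $\mathcal S$ be a connected subset of the cube $\{\pm1\}^{2N}$ which contains the four points $(\pm s,\pm s')$ for every $\tau$. Joining each such point to a fixed one, we can arrange that $|\mathcal S|\le n^{1.5}$.

\textbf{Combining the two.} By the bounded differences inequality, a function of $\xi$ which changes by at most $\Lambda$ with each vertex is within $n^{0.55}\Lambda$ of its mean, except with probability $2\exp(-2n^{0.1})$. So with probability $1-o(1)$ all of the following hold:
\begin{itemize}
\item $\Delta_\tau=\Omega(n^{h-0.95})$ for every $\tau$;
\item $f(U_{\tau_0}\cup\xi)$ is within $O(n^{h-0.45})$ of its mean;
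\item $D_{U_{\tau_0}\cup\xi}(x)$ is within $O(n^{h-1.45})$ of its mean for every $x\in P_1$.
\end{itemize}

Fix such a $\xi$. The second property and \eqref{eq:step} give $f_{\tau_1}(\omega)<y\le f_{\tau_0}(\omega)$ for all $\omega$. Let $\tau$ be the last index with $\max_{\mathcal S}f_\tau\ge y$. By \eqref{eq:step} this maximum is at most $y+O(n^{h-1})$, so the first property gives $\min_{\mathcal S}f_\tau<y$.

Changing one coordinate of $\omega$ changes $f_\tau$ by $D_U(x)-D_U(x')$, where $x,x'\in P_1$ and $U$ differs from $U_{\tau_0}\cup\xi$ in $O(n^{0.72})$ vertices. By the third property and \eqref{eq:lip}, this change is $O(n^{h-1.28})$. As $\mathcal S$ is connected, some $\omega\in\mathcal S$ has $|f_\tau(\omega)-y|\le n^{h-1.2}$.

There are fewer than $n^{2.3}$ pairs $(\tau,\omega)$, so one of them works with probability at least $n^{-3}$. We take $Y=U_\tau\cup S(\omega)$ for that pair.

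\subsection{The proof of Lemma \ref{lem:low}}

The reduction to small tuples requires a supply of tuples which can be chosen one block at a time.

\begin{definition}
Let $V_1,\dots,V_j$ be disjoint sets. Let $\mathcal F$ be a nonempty family of sequences $(\mathbf x_1,\dots,\mathbf x_j)$, where $\mathbf x_s$ is a $k$-tuple of distinct elements of $V_s$. We call $\mathcal F$ $m$-\textbf{branching} if, for every member and every $s\in[j]$, there are $m$ members which begin with the same $\mathbf x_1,\dots,\mathbf x_{s-1}$ and whose $s$th tuples are pairwise disjoint.
\end{definition}

Let $\mathcal Z(\mu)$ be the law of the difference of two independent Poisson variables of mean $\mu/4$. If $Z$ has this law, then
\begin{equation}\label{eq:skellam}
\E\,\e(tZ)=\exp(-\mu\sin^2\pi t).
\end{equation}
By Fourier inversion, all its point probabilities are $O(\mu^{-1/2})$.

\begin{lemma}\label{lem:tuples}
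Let $g$ be a real multilinear polynomial of degree at most $j$ in independent uniform variables $\xi_x\in\{0,1\}$. Let $V_1,\dots,V_j$ be disjoint sets of indices, and let $T(x_1,\dots,x_j)$ be the coefficient of $\xi_{x_1}\cdots\xi_{x_j}$, for $x_s\in V_s$. Let $\mathcal F$ be $m$-branching. For each $s$, let $0<\mu_s\le m/k$, and let $v_{s,1},v_{s,2},\dots\in\{0,\pm1\}^k$ have disjoint supports. Then there is a member of $\mathcal F$ such that, with $v_{s,q}$ regarded as a vector supported on $\mathbf x_s$,
\[
|\E\,\e(g)|^{2^j}\le\E\,\e\Big(T\Big(\sum_qZ_{1,q}v_{1,q},\dots,\sum_qZ_{j,q}v_{j,q}\Big)\Big).
\]
Here the $Z_{s,q}$ are independent, and $Z_{s,q}$ has law $\mathcal Z(\mu_s)$.
\end{lemma}

This lemma is also proved later. We turn to Lemma \ref{lem:low}, in which we may take $A$ to be a positive integer.

Let $j\ge2$ be least such that $\lambda=|\theta|n^{h-j}$ is at most $n^{-0.1}$. Then $j\le h$. Moreover $\lambda\ge n^{-0.9}$ if $j=2$, and $\lambda\ge n^{-1.1}$ otherwise. Put
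\[
\kappa=\frac1{100h},\qquad \ell=\lceil(n^\kappa/\lambda)^{2/j}\rceil,
\]
so that
\[
n^{20\kappa}\le\ell\le n^{0.91},\qquad \lambda\ell^{j/2}=\Theta(n^\kappa).
\]
Put $M=2A+2$, and fix $r$ with $r\kappa/h\ge2^h(A+hM+1)$.

Apply Lemma \ref{lem:frames} to $B$ and $U_0$, and call the frames it provides good. By averaging, there are disjoint sets $V_1,\dots,V_j\subseteq B$ of size $\ell$ such that $\Omega(\ell^{jk})$ good frames have $x_{s,\gamma}\in V_s$ for all $s,\gamma$. Condition on $\xi$ outside these sets. Our bounds will be uniform in this conditioning.

\textbf{Removing the higher terms.} Expand $X=\sum_Sc_S\prod_{x\in S}(\xi_x-\frac12)$ in the remaining indicators $\xi_x$. Each $c_S$ is an average of values $D_U(S)$ with $|U\triangle U_0|=O(n^{0.99})$. By \eqref{eq:lip},
\begin{equation}\label{eq:coeff}
c_S=D_{U_0}(S)+o(n^{h-|S|})=O(n^{h-|S|}).
\end{equation}
Write $X=X_{\le j}+X_{>j}$, splitting according to $|S|$. By orthogonality,
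\[
(\E|\theta X_{>j}|^2)^{1/2}=O(\lambda\ell^{(j+1)/2}/n)=O(n^{-1/2}).
\]
Bonami's inequality \cite[Chapter 9]{OD} says that the $L^M$ norm of a polynomial of degree at most $h$ in independent signs is at most $(M-1)^{h/2}$ times its $L^2$ norm. Replacing $\e(\theta X_{>j})$ by its Taylor polynomial of degree $M-1$ therefore changes $\E\,\e(\theta X)$ by $O(n^{-M/2})=O(n^{-A-1})$.

That Taylor polynomial is a combination of monomials in at most $hM$ variables each, and its coefficients have total absolute value $O(n^{hM})$. So it suffices to show that
\begin{equation}\label{eq:goal}
|\E\,\e(\theta X_{\le j})|=O(n^{-A-hM-1})
\end{equation}
after conditioning on any $hM$ or fewer further variables. Such conditioning does not change the coefficients of degree $j$ in the other variables. We discard the $O(\ell^{jk-1})$ frames which use a conditioned variable.

\textbf{Passing to one frame.} Regard each remaining good frame as a sequence of tuples $\mathbf x_s=(x_{s,\gamma})_\gamma$. Repeatedly delete all sequences beginning with a segment $\mathbf x_1,\dots,\mathbf x_{s-1}$ which does not have $m$ pairwise disjoint continuations $\mathbf x_s$. Such a segment has at most $k^2m\ell^{k-1}$ continuations, since each meets a maximal disjoint collection. So at most $jk^2m\ell^{jk-1}$ sequences are deleted in all, and an $m$-branching family survives for some $m=\Theta(\ell)$.

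Apply Lemma \ref{lem:tuples} with the vectors from the definition of a frame, and with every $\mu_s$ equal to $\mu=m/k$. Averaging over the $Z_{1,p}$ by \eqref{eq:skellam}, we obtain
\begin{equation}\label{eq:oneframe}
|\E\,\e(\theta X_{\le j})|^{2^j}\le\E\exp\Big(-\mu\sum_p\sin^2(\pi\theta w_p)\Big),\qquad w=\mathcal M(Z_2\otimes\dots\otimes Z_j).
\end{equation}
Here $Z_s=(Z_{s,q})_{q\in[r]}$, and $\mathcal M$ is the test matrix of the coefficients $c_S$ on some good frame. By \eqref{eq:coeff}, all singular values of $\mathcal M$ are $\Theta(n^{h-j})$. In Euclidean norms, then,
\[
|\theta w|=\Theta(\lambda|Z_2|\cdots|Z_j|).
\]

The point probability bound for $\mathcal Z(\mu)$ and the Chernoff bound show that, except with probability $O(n^{-r\kappa/j})$,
\[
\ell^{1/2}n^{-\kappa/j}\le|Z_s|\le\ell^{1/2}\log n\qquad(2\le s\le j).
\]
The upper bounds give $|\theta w|=O(n^\kappa\ell^{-1/2}\log^hn)=o(1)$, so that $\sin^2(\pi\theta w_p)\ge(\theta w_p)^2$. The lower bounds then give
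\[
\mu\sum_p\sin^2(\pi\theta w_p)=\Omega(\lambda^2\ell^jn^{-2\kappa(j-1)/j})=\Omega(n^{2\kappa/j}).
\]
Thus \eqref{eq:oneframe} is $O(n^{-r\kappa/j})$, and \eqref{eq:goal} follows from the choice of $r$.

\subsection{The proof of Lemma \ref{lem:high}}

Here we use only the coefficients of degree $h$, but we need tuples of logarithmic length. They are supplied by part (b) of the next lemma, whose proof is deferred.

\begin{lemma}\label{lem:embed}
There are positive constants $c(C,k)$ and $c'(C)$ such that the following hold in every sufficiently large $C$-Ramsey graph on $n$ vertices. Let $F$ be a graph on $[k]$.
\begin{itemize}
\item[(a)] If $k$ is fixed, there are at least $c(C,k)n^k$ labelled induced copies of $F$.
\item[(b)] If $k\le c'(C)\log n$, there are disjoint vertex sets $W_1,\dots,W_k$ and a family of \textbf{admissible} sequences, including the empty one, as follows. Each admissible $(x_1,\dots,x_i)$ lies in $W_1\times\dots\times W_i$ and is a labelled induced copy of $F[\{1,\dots,i\}]$. Its initial segments are admissible, and if $i<k$ it has at least $n^{0.8}$ admissible extensions by one vertex.
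\end{itemize}
\end{lemma}

Apply part (b) to the $2C$-Ramsey graph $G[B]$. Let $F$ consist of $r$ disjoint copies of $H$, where $r$ is as large as the lemma permits. Thus $r\ge c_1\log n$ for some $c_1=c_1(C,H)>0$. List first the $r$ copies of the first vertex of $H$, then the $r$ copies of the second, and so on.

The complete admissible sequences, cut into $h$ consecutive $r$-tuples, form an $m$-branching family with $m=\lfloor n^{1/2}\rfloor$. Indeed, to build a further disjoint continuation we need only avoid fewer than $m$ vertices at each step, and there are at least $|B|^{0.8}$ choices.

The coefficient in $X$ of a monomial of degree $h$ is the number of copies of $H$ on the corresponding vertices. Since $H$ is connected, on our induced copy of $F$ this coefficient is $1$ when the vertices form one component, and $0$ otherwise. Apply Lemma \ref{lem:tuples} with the $v_{s,q}$ the standard basis vectors, with $\mu_1=m/r$, and with $\mu_2=\dots=\mu_h=\mu_0$ for a constant $\mu_0$. This gives
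\[
|\E\,\e(\theta X)|^{2^h}\le\big(\E\,\e(\theta Z_1\cdots Z_h)\big)^r=\Big(\E\exp\big(-\mu_1\sin^2(\pi\theta Z_2\cdots Z_h)\big)\Big)^r,
\]
where the $Z_s$ are independent with laws $\mathcal Z(\mu_s)$.

Put $\epsilon=\exp(-2^hA/c_1)$. Choose $\mu_0$, and then $q_0$, so large that
\[
\P(0<|Z_2\cdots Z_h|\le q_0)\ge1-\epsilon/2,
\]
and set $Q=q_0!$. If $\|Q\theta\|\ge n^{-0.2}$, then $\|q\theta\|\ge n^{-0.2}/Q$ for all integers $0<|q|\le q_0$. Since $\mu_1n^{-0.4}\to\infty$, the inner expectation above is at most $\epsilon/2+o(1)\le\epsilon$. Finally, $\epsilon^r\le n^{-2^hA}$, as required.

\subsection{The proof of Lemma \ref{lem:interp}}

Choose $v_1\in[y,y+Q)$ congruent to $v_0$ modulo $Q$, and write $v_0=v_1+Qt_0$. Then $|t_0|\le W+1$. Let $\omega(\theta)$ be $Q\theta$ minus its nearest integer. For real $t$, define
\[
\psi(t)=\operatorname{Re}\int_{\{\theta\in[0,1]:\ \|Q\theta\|<\theta_0\}}\E[\e(\theta Z)]\;\e(-\theta v_1-\omega(\theta)t)\,d\theta.
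\]
By Fourier inversion, $|\psi(t)-p(v_1+Qt)|\le\epsilon$ for every integer $t$. Differentiating under the integral gives $|\psi^{(d)}|\le(2\pi\theta_0)^d$.

We interpolate $\psi$ at $0,1,\dots,d-1$, each of which is within $2W$ of $t_0$. Lagrange's formula with remainder gives
\[
|\psi(t_0)|\le d(2W)^{d-1}\max_{0\le i<d}|\psi(i)|+(2W)^d(2\pi\theta_0)^d.
\]
The points $v_1+Qi$ lie in $[y,y+dQ)$, and the lemma follows.

\subsection{The proof of Lemma \ref{lem:tuples}}

Apply the Cauchy-Schwarz inequality once for each $V_s$, introducing an independent copy $\xi'_x$ of each variable in that set. This bounds $|\E\,\e(g)|^{2^j}$ by the expectation of $\e$ applied to the alternating sum of $g$ over the $2^j$ choices of copies. A monomial survives in this sum only if it meets every $V_s$. As $g$ has degree at most $j$, we get
\[
|\E\,\e(g)|^{2^j}\le\E\,\e(T(z_1,\dots,z_j)),\qquad z_s=(\xi_x-\xi'_x)_{x\in V_s}.
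\]

We now replace $z_1,\dots,z_j$ in turn. Suppose $\mathbf x_1,\dots,\mathbf x_{s-1}$ have been chosen and the corresponding arguments replaced. With every argument but the $s$th held fixed, $T$ is a linear function $\Lambda$ of that argument. The expectation over $z_s$ equals
\[
\prod_{x\in V_s}\cos^2\pi\Lambda(x)\le\exp\Big(-\sum_{x\in V_s}\sin^2\pi\Lambda(x)\Big).
\]
Take $m$ pairwise disjoint continuations $\mathbf x^{(1)},\dots,\mathbf x^{(m)}$. By the inequality of the arithmetic and geometric means, the last expression is at most
\[
\frac1m\sum_{i=1}^m\exp\Big(-m\sum_{x\in\mathbf x^{(i)}}\sin^2\pi\Lambda(x)\Big).
\]
Take expectations over the other arguments, and let $\mathbf x_s$ be a continuation whose term has the largest expectation.

We have $|\sin(a+b)|\le|\sin a|+|\sin b|$, and the $v_{s,q}$ have disjoint supports. So by Cauchy-Schwarz,
\[
\mu_s\sum_q\sin^2\pi\Lambda(v_{s,q})\le\mu_sk\sum_{x\in\mathbf x_s}\sin^2\pi\Lambda(x)\le m\sum_{x\in\mathbf x_s}\sin^2\pi\Lambda(x).
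\]
By \eqref{eq:skellam}, replacing $z_s$ by $\sum_qZ_{s,q}v_{s,q}$ therefore does not decrease the expectation. After $j$ steps we have the lemma.

\subsection{The proof of Lemma \ref{lem:frames}}

Let $a(\cdot,\cdot)$ be the adjacency function of $G$. For an injection $\iota:[j]\to V(H)$, let $F_\iota$ be the graph on $[j]$ in which $st$ is an edge when $\iota(s)\iota(t)$ is an edge of $H$. For $x=(x_1,\dots,x_j)$, put $\chi_\iota(x)=\prod_{st\in F_\iota}a(x_s,x_t)$. Sorting copies of $H$ by the roles played by the $x_s$, we have for distinct $x_s\notin U$
\begin{equation}\label{eq:expand}
D_U(x)=n^{h-j}\sum_\iota\chi_\iota(x)\alpha_\iota(x).
\end{equation}
Here $n^{h-j}|\mathrm{Aut}(H)|\,\alpha_\iota(x)$ counts injections of $V(H)\setminus\iota([j])$ into $U$ which, together with $\iota(s)\mapsto x_s$, preserve all edges of $H$ not contained in $\iota([j])$. This defines $\alpha_\iota\in[0,1]$ on all of $P^j$. We first make these weights nearly constant, by an energy increment of the kind used in weak regularity lemmas \cite{FK}.

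\begin{claim}
For every fixed $\epsilon>0$ there is a $P'\subseteq P$ with $|P'|=\Omega(|P|)$ such that every $\alpha_\iota$ has variance at most $h\epsilon$ on $(P')^j$.
\end{claim}

\begin{proof}
For $I\subseteq V(H)$ and $\phi:V(H)\to V$, put $u_x(I,\phi)=\prod_{l\in I}a(x,\phi(l))$. Use the inner product which sums over $I$ and averages over $\phi$. Then $|u_x|\le K:=2^{h/2}$. As a function of one variable $x_s$, with the others fixed, $\alpha_\iota$ has the form $\langle u_{x_s},w\rangle$ with $|w|\le1$.

Start with $P'=P$, and let $\bar u$ be the mean of $u_x$ over $P'$. Suppose that for some unit vector $w$, the function $g(x)=\langle u_x-\bar u,w\rangle$ has $\E g^2>\epsilon$ on $P'$. Since $|g|\le2K$, we have $\E|g|\ge\epsilon_1:=\epsilon/2K$. The parts $\{g>0\}$ and $\{g\le0\}$ then have proportions $\pi_1,\pi_2\ge\epsilon_1/4K$. Their means $\bar u_1,\bar u_2$ satisfy
\[
\sum_i\pi_i|\bar u_i|^2=|\bar u|^2+\sum_i\pi_i|\bar u_i-\bar u|^2\ge|\bar u|^2+(\E|g|)^2.
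\]
Passing to one of the parts thus increases $|\bar u|^2$ by at least $\epsilon_1^2$. This can happen at most $K^2/\epsilon_1^2$ times.

At the end, each $\alpha_\iota$ has variance at most $\epsilon$ in any one variable, whatever the values of the others. By the Efron-Stein inequality, its total variance is at most the sum of these $j$ expected conditional variances.
\end{proof}

Let $\bar\alpha_\iota$ be the mean of $\alpha_\iota$ on $(P')^j$. We next show that $\bar\alpha_\iota\ge c_2$ for a constant $c_2>0$ which does not depend on $\epsilon$. By convexity, $j$ independent random vertices of $P'$ have on average at least $c_0^jn$ common neighbors in $U$. With probability at least $c_0^j/2$ they therefore have at least $c_0^jn/2$. By Lemma \ref{lem:embed}(a), such a common neighborhood contains $\Omega(n^{h-j})$ labelled cliques of order $h-j$. Each of these is counted by $\alpha_\iota$. (If $j=h$, then $\alpha_\iota$ is simply $1/|\mathrm{Aut}(H)|$.)

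Since $H$ is connected, at least one $F_\iota$ is connected. Hence
\[
\beta:=\sum_{\iota:\ F_\iota\text{ connected}}\bar\alpha_\iota\ge c_2.
\]

Now we compute the test matrix of $\chi_\iota$ on a frame. We have $\chi_\iota(x_{1,\gamma_1},\dots,x_{j,\gamma_j})=1$ exactly when $\gamma_s$ is constant on each component of $F_\iota$. Each entry of the test matrix is therefore a product over the components $I$, and the factor for $I$ is a multiple of
\[
\sum_{\sigma\in\Sigma}\prod_{s\in I}\sigma_s.
\]
This sum vanishes unless $I=[j]$. If $F_\iota$ is connected, the $(p,q)$ entry is $2^{j-1}$ when $p=q$ and $0$ otherwise. So the test matrix of $\sum_\iota\bar\alpha_\iota\chi_\iota$ is $2^{j-1}\beta$ times the identity.

For large $n$ the graph $G[P']$ is $3C$-Ramsey. By Lemma \ref{lem:embed}(a) it contains at least $c_3|P'|^{jk}$ frames, where $c_3>0$ is also independent of $\epsilon$. By the claim and Chebyshev's inequality, all but $k^jh^{j+1}\epsilon^{1/2}|P'|^{jk}$ of these frames satisfy
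\[
|\alpha_\iota(x_{1,\gamma_1},\dots,x_{j,\gamma_j})-\bar\alpha_\iota|\le\epsilon^{1/4}\qquad\text{for all }\iota,\gamma_1,\dots,\gamma_j.
\]
Choose $\epsilon$ small in terms of $c_2,c_3,h$ and $r$. Then at least half of the frames qualify. By \eqref{eq:expand}, on each of them the test matrix of $n^{j-h}D_U$ is within $c_2$ of $2^{j-1}\beta$ times the identity in operator norm. Its least singular value is thus at least $c_2$. Since $|P'|=\Omega(|P|)$, the lemma follows.

\subsection{The proof of Lemma \ref{lem:embed}}

By Theorem \ref{thm:ES}, there is an $\epsilon_0=\epsilon_0(C)$ such that every set of at least $n^{1/4}$ vertices has density in $[\epsilon_0,1-\epsilon_0]$. Put $\rho=\epsilon_0/8$, $k_0=\lceil2/\epsilon_0\rceil$ and $K=4k_0$. Say that a vertex \textbf{splits} a set $W$ if it has at least $\rho|W|$ neighbors and at least $\rho|W|$ non-neighbors in $W$.

\begin{claim}
If $n^{-1/(2K)}\le\nu\le1/4$, there is a set $R$ with $|R|\ge\nu^Kn$ such that every $W\subseteq R$ with $|W|\ge\nu|R|$ is split by all but at most $\nu|R|$ vertices of $R$.
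\end{claim}

\begin{proof}
Suppose not. Put $t=\lfloor\nu^{K+1}n/4\rfloor\ge n^{1/4}$ and $R_0=V$. For $1\le i\le2k_0$, suppose that $|R_{i-1}|\ge\nu^{2(i-1)}n$, and let $W\subseteq R_{i-1}$ witness the failure of the claim for $R_{i-1}$. There is a set $S_i\subseteq R_{i-1}$ of $t$ vertices which either all have fewer than $\rho|W|$ neighbors in $W$, or all have fewer than $\rho|W|$ non-neighbors in $W$.

At least half of the vertices of $W$ have at most $2\rho t$ neighbors (respectively, non-neighbors) in $S_i$. Let $R_i$ consist of those which lie outside $S_i$. Then $|R_i|\ge|W|/4\ge\nu^2|R_{i-1}|$, so the process continues.

The sets $S_i$ are disjoint, and $k_0$ of them are of the same kind. The union of these has density at most $1/k_0+2\rho<\epsilon_0$ in $G$ or in its complement, a contradiction.
\end{proof}

Take disjoint sets $W_1,\dots,W_k\subseteq R$ of size $w=\lfloor|R|/k\rfloor$, and suppose that
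\begin{equation}\label{eq:room}
\rho^kw\ge2k\nu|R|.
\end{equation}
Given a labelled induced copy $(x_1,\dots,x_i)$ of $F[\{1,\dots,i\}]$ with $x_l\in W_l$, a \textbf{candidate} for $l>i$ is a vertex of $W_l$ whose adjacencies to $x_1,\dots,x_i$ are those prescribed by $F$. Call the sequence admissible if its proper initial segments are admissible and every $l>i$ has at least $\rho^iw$ candidates. Any candidate for $i+1$ which splits all the later candidate sets gives an admissible extension. There are at least $\rho^iw-k\nu|R|\ge\rho^kw/2$ such candidates.

For (a), take $\nu$ to be a constant small enough for \eqref{eq:room}. We obtain at least $(\rho^kw/2)^k=\Omega(n^k)$ copies. For (b), take $\nu=n^{-1/(10K)}$, and choose $c'(C)$ so that $\rho^k\ge\nu^{1/2}$. Then $|R|\ge n^{0.9}$, condition \eqref{eq:room} holds, and $\rho^kw/2\ge n^{0.8}$.

\section{The Proof of Theorem \ref{thm:main}}\label{sec:main}

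Two things remain: to bring $y$ into the range of Theorem \ref{thm:gaps}, and to correct the bounded error. For the first we pass to a smaller Ramsey graph.

\begin{lemma}\label{lem:sample}
For every $C$ there is a $C'$ such that every sufficiently large $C$-Ramsey graph on $n$ vertices has an induced $C'$-Ramsey subgraph on $s$ vertices, for each $5\le s\le n$.
\end{lemma}

Assume this for the moment. Let $C'$ be the constant it gives for $2C$, and let $L=L(C',H)$ be as in Theorem \ref{thm:gaps}. By taking $\delta$ small we may assume that $n$ is large, since $y=0$ is attained by the empty set.

Apply Lemma \ref{lem:embed}(a) to the graph made of $L$ disjoint copies of $H$ and one isolated vertex. By averaging, $G$ contains $L$ disjoint induced copies of $H$ with no edges between them, together with a set $V'$ of $\Omega(n)$ further vertices adjacent to none of them. As $H$ is connected, adding $i$ of these copies to any $U\subseteq V'$ increases $f(U)$ by exactly $i$. The graph $G[V']$ is $2C$-Ramsey.

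By Lemma \ref{lem:embed}(a) again, there is a $c_4>0$ such that every large $C'$-Ramsey graph on $s$ vertices contains at least $c_4s^h$ copies of $H$. Let $y_0$ be a large constant, suppose that $y_0\le y\le\delta n^h$, and put
\[
s=\lceil(2y/c_4)^{1/h}\rceil.
\]
If $\delta$ is small then $s\le|V'|$, so Lemma \ref{lem:sample} gives a $C'$-Ramsey subgraph of $G[V']$ on $s$ vertices. Since
\[
c_4s^h/4\le y-L\le c_4s^h/2,
\]
Theorem \ref{thm:gaps} applies to this subgraph with $\eta=c_4/4$ and target $y-L$. It gives a $U\subseteq V'$ with $y-L\le f(U)\le y$. Adding $y-f(U)$ of the reserved copies produces a set with exactly $y$ copies of $H$.

If instead $0<y<y_0$, Lemma \ref{lem:embed}(a) gives an induced subgraph consisting of $y$ disjoint copies of $H$. This completes the proof.

\subsection{The proof of Lemma \ref{lem:sample}}

If $s\ge n^{1/4}$, any $s$ vertices induce a $4C$-Ramsey graph. Suppose then that $s<n^{1/4}$, and take $\epsilon_0$ as in the proof of Lemma \ref{lem:embed}. We count independent sets by the method of Kleitman and Winston \cite{KW}.

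Given an independent set $I$, start with $R=V$ and $I_0=\emptyset$. While $|R|>n/s^2$, consider a vertex of maximum degree in $G[R]$, breaking ties by a fixed order. If it is not in $I$, delete it from $R$. Otherwise add it to $I_0$, and delete it and its neighbors from $R$. A step of the second kind removes at least $\epsilon_0|R|$ vertices, so
\[
|I_0|\le q:=\lceil2\epsilon_0^{-1}\log s\rceil.
\]
The final set $R$ is determined by $I_0$, and $I\subseteq I_0\cup R$.

Put $k=2q+1$. It follows that $G$ has at most $\sum_{i\le q}n^i(n/s^2)^{k-i}$ independent sets of size $k$. A uniformly random set of $s$ vertices contains each one with probability at most $(s/n)^k$. The expected number it contains is therefore at most
\[
\sum_{i\le q}s^{2i-k}\le2/s.
\]
The same bound holds for cliques. As $4/s<1$, some set of $s$ vertices contains no clique or independent set of size $k=O(\log s)$.

\section{Further Directions and Conjectures}

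\subsection{The full range of counts}
We removed the error in Theorem \ref{thm:gaps} by setting aside copies of $H$ and discarding their neighbors. This costs a constant proportion of the graph, and it is the only reason why Theorem \ref{thm:main} stops at $\delta n^h$. We expect the exact analogue of Theorem \ref{thm:KSSS} to hold.

\begin{conjecture}
Fix $C,\eta>0$ and a connected graph $H$. In every sufficiently large $C$-Ramsey graph, $f$ takes every integer value between $0$ and $(1-\eta)f(V)$.
\end{conjecture}

\subsection{Induced copies}
For induced copies of $H$, the expansion \eqref{eq:expand} acquires negative terms, and the quantity $\beta$ in the proof of Lemma \ref{lem:frames} need not be bounded away from zero. Our argument therefore does not answer the following question, except when $H$ or its complement is a clique.

\begin{question}
Let $H$ be any graph on $h\ge2$ vertices. Is every integer up to $\delta(C,H)n^h$ the number of induced copies of $H$ in some induced subgraph of a given $C$-Ramsey graph on $n$ vertices?
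\end{question}

\end{document}
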